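\documentclass[a4paper,10pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amssymb,fullpage,hyperref}

\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Proposition}[Theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{Question}[Theorem]{Question}
\newtheorem{Definition}{Definition}
\newtheorem{Remark}{Remark}

\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\St}{St}
\DeclareMathOperator{\Mat}{Mat}
\DeclareMathOperator{\Irr}{Irr}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\Stab}{Stab}
\DeclareMathOperator{\Ann}{Ann}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\codim}{codim}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\NN}{\mathbb{N}}
\newcommand{\ZZ}{\mathbb{Z}}

\begin{document}
\title{On the representation growth of $\SL_d$ over rings of higher dimension}
\author{Claude}
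\date{Autonomous unpublished manuscript}
\maketitle

Abstract: We count the irreducible complex representations of $\SL_d$ over commutative rings of Krull dimension $n\geq 2$. Let $R$ be a complete regular local ring of dimension $n$ with finite residue field of characteristic prime to $d$. We prove that $\SL_d(R)$ has $N^{2^n-2+o(1)}$ continuous irreducible representations of dimension at most $N$. In particular, the exponent depends neither on $d$ nor on the characteristic. We also prove that the profinite completions of the universal lattices $\SL_d(\ZZ[y_1,\dots,y_{n-1}])$, $d\geq 3$, have polynomial representation growth.

\tableofcontents

\section{Introduction}

Fix a prime $p$, an integer $d\geq 2$, and a complete regular local ring $(R,\m)$ of dimension $n$ whose residue field $k=\mathbb{F}_q$ has characteristic $p$. The basic examples are $\mathbb{F}_q[\![x_1,\dots,x_n]\!]$ and $\ZZ_p[\![y_1,\dots,y_{n-1}]\!]$. The group $\SL_d(R)$ is the standard example of an analytic group over $R$, a class of groups studied by Lubotzky--Shalev \cite{LS}. Its discrete counterpart is Shalom's \emph{universal lattice} \cite{Sh}
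$$
\SL_d(\ZZ[y_1,\dots,y_{n-1}]),\qquad d\geq 3.
$$
This group surjects onto the elementary group of every commutative ring with $n-1$ generators. Its finite quotients were studied by Kassabov--Nikolov \cite{KN}, who proved property $(\tau)$ and described the congruence kernel in terms of $K_2$.

For a profinite group $G$, let $r_N(G)$ be the number of isomorphism classes of continuous irreducible complex representations of dimension at most $N$. For a discrete group we use the same notation for the profinite completion, so that we count representations with finite image. One says that $G$ has \emph{polynomial representation growth} if
$$
\alpha(G)=\limsup_{N\to\infty}\frac{\log r_N(G)}{\log N}
$$
is finite. For infinite profinite $G$, this number is the abscissa of convergence of the zeta function $\sum_\pi(\dim\pi)^{-s}$.

\subsection{Representation growth in dimension one}

Lubotzky--Martin \cite{LM} showed that, for arithmetic groups in characteristic zero, polynomial representation growth is equivalent to the congruence subgroup property. Much work has gone into the exponent since then. One has $\alpha(\SL_2(\ZZ_p))=1$ for odd $p$ by Jaikin-Zapirain \cite{JZ}, and $\alpha(\SL_3(\ZZ_p))=2/3$ by Avni--Klopsch--Onn--Voll \cite{AKOV}. For general $d$, Larsen--Lubotzky \cite{LL} proved the lower bound $1/15$. Aizenbud--Avni \cite{AA} proved an upper bound independent of $d$, which Budur \cite{Bu} lowered to $2$. I know of no formula valid for all $d$.

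Two tools of this theory are lost in higher dimension. The first is the orbit method, since $\SL_d(R)$ is no longer a $p$-adic Lie group. The second is counting by level, which works in dimension one because there are few ideals of given index. Every subspace of $\m^s/\m^{s+1}$ defines an ideal of $R$, so there are at least $q^{c\ell^{2-2/n}}$ ideals of colength at most $\ell$, for some $c>0$ and all large $\ell$ (cf.\ Iarrobino \cite{Ia}). For $n\geq 3$, the number of principal congruence subgroups of index at most $N$ therefore grows faster than any power of $N$.

\subsection{The results}

This leaves two problems in higher dimension. The first is qualitative.

\begin{Question}\label{Q1}
Do the universal lattices have polynomial representation growth?
\end{Question}

The second asks for the local exponent.

\begin{Question}\label{Q2}
Is $\alpha(\SL_d(R))$ finite when $n\geq 2$, and what is its value?
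\end{Question}

The main theorem answers the first question, and it answers the second whenever $p\nmid d$.

\begin{Theorem}\label{main}
Let $n\geq 2$.
\begin{enumerate}
\item[(a):] If $p\nmid d$, then
$$
\lim_{N\to\infty}\frac{\log r_N(\SL_d(R))}{\log N}=2^n-2.
$$
\item[(b):] If $d\geq 3$, then
$$
2^n-2\leq\alpha\big(\SL_d(\ZZ[y_1,\dots,y_{n-1}])\big)<\infty .
$$
\end{enumerate}
\end{Theorem}

\begin{Remark}
Part (b) counts all irreducible representations with finite image, including those that are non-trivial on the congruence kernel. By passing to quotients, it gives polynomial representation growth for the elementary group $E_d(A)$, $d\geq 3$, of every finitely generated commutative ring $A$.
\end{Remark}

\begin{Remark}
I am not aware of an earlier polynomial bound for $n\geq 3$, or of an earlier computation of the exponent for any $n\geq 2$. I do not determine the exponent in (b), nor the one in (a) when $p\mid d$; see subsection \ref{sec:questions}.
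\end{Remark}

\subsubsection{The local case}

The lower bound comes from large abelian normal subgroups and takes a few lines. For the upper bound, we filter the first congruence subgroup by the monomials $x^\gamma$ in a regular system of parameters. Each graded piece is a copy of $\g=\mathfrak{sl}_d(k)$. To an irreducible character $\chi$ we attach the spaces $U_\gamma$ of leading terms of elements at which $\chi$ does not vanish. Their codimensions add up to $2\log_q\chi(1)$.

We then rebuild $\chi$ by Clifford theory, beginning at the deepest monomial. At $\gamma$ one has to choose a character of $\g$, and its values on $[U_\delta,U_{\delta'}]$ are forced whenever $\delta+\delta'=\gamma$. The count thus becomes an inequality between codimensions in a graded Lie algebra. Such inequalities were used for subgroup growth in \cite{LS} and by Ab\'ert--Nikolov--Szegedy \cite{ANS}. The step-by-step reconstruction resembles the Berlekamp--Massey--Sakata algorithm for recurrent arrays \cite{Sa}.

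To reach the exact exponent, one must know that the $U_\gamma$ behave like the leading terms of an $R$-module. This follows from a commutator identity (Lemma \ref{balanced}), which allows scalars to move from one entry of a commutator to the other. The same identity bounds the stabilizers of the constituents of $\chi$ on deep subgroups. Using these stabilizers in place of one of the two factors $U_\delta$ saves a factor $2$, and the resulting bound matches the lower one.

\subsubsection{The universal lattices}

Here we count by level, but only over the ideals that can occur. The level of an irreducible representation turns out to be the intersection of a bounded number of annihilators of additive characters of the ring (Lemma \ref{level}). These characters are polynomially many (Lemma \ref{additive}), although the ideals are not.

\subsection{Outline of the contents}

Section \ref{sec:characters} concerns characters of finite groups. After some reminders in subsection \ref{sec:clifford}, it treats groups $1+A$ with $A$ a nilpotent $R$-algebra, and ends with Proposition \ref{shift}. Section \ref{sec:counting} contains the counting. Subsections \ref{sec:reduction}--\ref{sec:proof} prove Theorem \ref{main}(a), subsection \ref{sec:universal} proves (b), and subsection \ref{sec:questions} lists what remains open.

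\section{Some results on characters of algebra groups}\label{sec:characters}

We write $[u,v]=uvu^{-1}v^{-1}$ in groups. We do not distinguish an irreducible representation from its character when no confusion can arise. Standard Clifford theory is used as in \cite[Ch.~6, 11]{Is}.

\subsection{Reminders on Clifford theory}\label{sec:clifford}

Let $H$ be a finite group and let $Q'\subset Q$ be normal subgroups such that $V=Q/Q'$ is central in $H/Q'$. For $\chi\in\Irr(H)$, the irreducible constituents of $\chi|_Q$ form an $H$-orbit $O_Q(\chi)$. The character group $V^*$ acts on such orbits by twisting. Let $S(\chi)\subset V^*$ be the stabilizer of $O_Q(\chi)$, and put $U(\chi)=S(\chi)^\perp\subset V$.

\begin{Lemma}\label{step}
\begin{enumerate}
\item[(a):] $U(\chi)$ is the set of cosets of $Q'$ in $Q$ on which $\chi$ is not identically zero.
\item[(b):] $\langle\chi,\chi\rangle_{Q'}=[V:U(\chi)]\,\langle\chi,\chi\rangle_Q$.
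\item[(c):] If $O_{Q'}(\chi_1)=O_{Q'}(\chi_2)$, then $O_Q(\chi_2)=\beta\, O_Q(\chi_1)$ for some $\beta\in V^*$.
\end{enumerate}
\end{Lemma}

\begin{proof}
The restriction $\chi|_Q$ is a multiple of an orbit sum. Hence $\langle\lambda\chi,\chi\rangle_Q$ equals $\langle\chi,\chi\rangle_Q$ for $\lambda\in S(\chi)$, and it vanishes for the other $\lambda\in V^*$. These numbers are the Fourier coefficients of the function $f$ on $V$ that averages $|\chi|^2$ over cosets. So
$$
f=\langle\chi,\chi\rangle_Q\,|S(\chi)|\,\mathbf{1}_{U(\chi)},
$$
which gives (a) and (b). Part (c) follows from $\Ind_{Q'}^Q\Res^Q_{Q'}\theta=\bigoplus_{\beta\in V^*}\beta\theta$.
\end{proof}

Now let $\theta$ be an irreducible representation of $Q$. For $u\in\Stab_H(\theta)$, choose an operator $P(u)$ with $P(u)\theta(z)P(u)^{-1}=\theta(uzu^{-1})$ for all $z\in Q$. If $u,v\in\Stab_H(\theta)$ and $[u,v]\in Q$, Schur's lemma gives a scalar $c_\theta(u,v)$, independent of the choices, with
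$$
[P(u),P(v)]=c_\theta(u,v)\,\theta([u,v]).
$$
The next lemma is the usual argument behind Gallagher's good elements \cite{Ga}.

\begin{Lemma}\label{good}
Let $u,v$ be as above.
\begin{enumerate}
\item[(a):] For $\beta\in V^*$, one has $\Stab_H(\beta\theta)=\Stab_H(\theta)$ and $c_\theta(u,v)=c_{\beta\theta}(u,v)\,\beta([u,v])$.
\item[(b):] Let $\psi$ be a representation of a subgroup containing $Q,u,v$, and suppose that $\psi|_Q$ is a multiple of $\theta$. If $\psi(u)$ or $\psi(v)$ has non-zero trace, then $c_\theta(u,v)=1$.
\end{enumerate}
\end{Lemma}

\begin{proof}
Since $\beta$ is $H$-invariant, the same operators $P(u)$ serve for $\theta$ and for $\beta\theta$. This proves (a). For (b), write $\psi(g)=P(g)\otimes\sigma(g)$, where $\sigma(g)$ acts on the multiplicity space. Then $[\sigma(u),\sigma(v)]=c_\theta(u,v)^{-1}$. If this scalar is not $1$, both $\sigma(u)$ and $\sigma(v)$ have trace zero.
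\end{proof}

\subsection{A commutator identity}

For the rest of this section, $A$ is a finite nilpotent associative $R$-algebra. Subalgebras and two-sided ideals are always $R$-submodules. Let $Z$ be an ideal and let $\zeta$ be a linear character of $1+Z$ that is invariant under $1+A$. For $a,b\in A$ with $ab,ba\in Z$, put
$$
\{a,b\}=\zeta([1+a,1+b]).
$$

\begin{Lemma}\label{balanced}
One has $\{a,b\}=\zeta(1-ba)\,\zeta(1-ab)^{-1}$. Consequently:
\begin{enumerate}
\item[(a):] $\{xa,b\}=\{a,xb\}$ whenever $x\in R$ and $xab,xba\in Z$.
\item[(b):] $\{aa',b\}=1$ for all $a,a'\in A$ whenever $Ab+bA\subset Z$.
\end{enumerate}
\end{Lemma}

\begin{proof}
Put $g=(1+a)^{-1}$ and $h=(1+b)^{-1}$. From $1-ab=(1+a)+(1+b)-(1+a)(1+b)$ we get
$$
g(1-ab)h=g+h-1=h(1-ba)g.
$$
Modulo $\ker\zeta$ the subgroup $1+Z$ is central. Thus $[g,h]$ is central modulo $\ker\zeta$, it agrees there with $[g^{-1},h^{-1}]$, and the formula follows. Part (a) is immediate from the formula.

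For $z\in Z$, invariance of $\zeta$ gives $\{a,z\}=1$, that is, $\zeta(1-za)=\zeta(1-az)$. Applying this with $z=ba$ and then with $z=a'b$ gives
$$
\zeta(1-baa')=\zeta(1-a'ba)=\zeta(1-aa'b),
$$
which is (b).
\end{proof}

\begin{Remark}
The elements $(1-ba)(1-ab)^{-1}$ are familiar from Vaserstein's description of $K_1$. For algebras over a finite field, a statement of the kind (a) is the key to the theorem that irreducible characters of $1+A$ are induced from linear characters of algebra subgroups. That theorem was stated by Gutkin and proved by Halasi \cite{Ha}; see also Boyarchenko \cite{Bo}. The induction in the next lemma is modelled on theirs. Here we need scalars from $\m$ as well, and we need control of stabilizers.
\end{Remark}

\subsection{Reduction to linear characters}

\begin{Definition}
Let $I$ be an ideal of $A$ and $\theta\in\Irr(1+I)$. A \emph{linear model} of $\theta$ in $A$ consists of a subalgebra $A_1$ and a $(1+A_1)$-invariant linear character $\zeta$ of $1+(A_1\cap I)$ such that
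$$
\theta=\Ind_{1+(A_1\cap I)}^{1+I}\zeta,\qquad \Stab_{1+A}(\theta)=(1+A_1)(1+I).
$$
\end{Definition}

Given a linear model, every $\chi\in\Irr(1+A)$ lying over $\theta$ is induced from a representation of $1+A_1$ on which $1+(A_1\cap I)$ acts through $\zeta$. Indeed, $\chi$ is induced from its Clifford correspondent $\psi$ on the stabilizer. The character $\zeta$ occurs once in $\theta$, so the $\zeta$-eigenspace of $\psi$ is a representation of $1+A_1$ of dimension $\psi(1)/\theta(1)$. Its induction to the stabilizer surjects onto $\psi$ and has the same dimension as $\psi$.

A \emph{simple pair} is a pair of ideals $I'\subset I$ with $I/I'$ of length one over $R$. By nilpotency, $AI+IA\subset I'$. Hence $(1+I)/(1+I')\simeq I/I'$ is central in $(1+A)/(1+I')$.

\begin{Lemma}\label{model}
\begin{enumerate}
\item[(a):] Every $\theta\in\Irr(1+I)$ has a linear model. In particular, its stabilizer has the form $1+A''$ for a subalgebra $A''$.
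\item[(b):] Let $I'\subset I$ be a simple pair, let $\chi\in\Irr(1+A)$ lie over $\theta'\in\Irr(1+I')$, and let $(A_1,\zeta)$ be a linear model of $\theta'$. Put $Z=A_1\cap I'$ and $L=A_1\cap I$. If $L=Z$, then $S(\chi)=(I/I')^*$. Otherwise $L/Z=I/I'$ and
$$
S(\chi)=\big\{\,\{a,\cdot\}\;:\;a\in A_1\big\}.
$$
In both cases $U(\chi)$ is either $0$ or $I/I'$.
\end{enumerate}
\end{Lemma}

\begin{proof}
We prove (a) by induction on the length of $I$, and obtain (b) along the way. For $I=0$ take $A_1=A$. Otherwise choose a simple pair $I'\subset I$, a constituent $\theta'$ of $\theta|_{1+I'}$, and a linear model $(A_1,\zeta)$ of $\theta'$. (For (b), take for $\theta$ a constituent of $\chi$ over $\theta'$.) With $Z$ and $L$ as in (b), the stabilizer of $\theta'$ in $1+I$ is $(1+L)(1+I')$.

Suppose that $L=Z$. Then $\theta$ is induced from $\theta'$, and its stabilizer is $\Stab(\theta')(1+I)$. So $(A_1,\zeta)$ is a linear model of $\theta$. Moreover $\theta$ is fixed by every twist.

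Suppose now that $L=R\ell+Z\neq Z$. The elements $1+r\ell$, $r\in R$, commute with each other, so $(1+L)/\ker\zeta$ is abelian. Thus $\zeta$ has $q$ extensions $\eta$ to $1+L$. Their inductions to $(1+L)(1+I')$ are the $q$ distinct extensions of $\theta'$. By the Clifford correspondence,
$$
\eta\longmapsto\theta_\eta=\Ind_{1+L}^{1+I}\eta
$$
is a bijection onto the set of irreducible characters of $1+I$ over $\theta'$.

If an element of $1+A$ sends $\theta_\eta$ to $\theta_{\eta'}$, we can multiply it by an element of $1+I$ so that it fixes $\theta'$, and then so that it lies in $1+A_1$. It then sends $\eta$ to $\eta'$. An element $1+a\in 1+A_1$ multiplies $\eta$ by $\{a,\cdot\}^{\pm1}$. This proves the formula in (b), and it shows that
$$
\Stab_{1+A}(\theta_\eta)=(1+A_2)(1+I),\qquad A_2=\{a\in A_1:\{a,L\}=1\}.
$$
By Lemma \ref{balanced}(a), $S(\chi)$ is stable under multiplication by $k$. Since $k^\times$ permutes the non-trivial characters of $k$ transitively, $S(\chi)$ is trivial or everything.

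It remains to see that $A_2$ is a subalgebra. By Lemma \ref{balanced}(b), the subgroup $1+A_2$ contains all $1+aa'$ with $a,a'\in A_1$. These elements generate $1+A_1^2$, as one checks on the quotients $A_1^j/A_1^{j+1}$. Since $(1+A_1)/(1+A_1^2)\simeq A_1/A_1^2$, the set $A_2$ is an additive subgroup containing $A_1^2$. It is stable under $R$ by Lemma \ref{balanced}(a). Finally $A_2\supset L$, so $(A_2,\eta)$ is a linear model of $\theta_\eta$.
\end{proof}

\subsection{Multiplication by a scalar preserves non-vanishing}

\begin{Proposition}\label{shift}
Let $J'\subset J$ and $I'\subset I$ be simple pairs in $A$. Let $x\in R$ satisfy $xJ\subset I$ and $xJ'\subset I'$, and suppose that $x$ induces an isomorphism $J/J'\simeq I/I'$. Let $A^\flat$ be an ideal containing $I$, $J$ and $xA$. Let $\chi\in\Irr(1+A)$, and let $\chi^\flat$ be an irreducible constituent of $\chi|_{1+A^\flat}$.

If $\chi$ vanishes on $(1+I)\smallsetminus(1+I')$, then $\chi^\flat$ vanishes on $(1+J)\smallsetminus(1+J')$.
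\end{Proposition}

\begin{proof}
Choose $\theta'\in\Irr(1+I')$ under $\chi^\flat$ and a linear model $(A_1,\zeta)$ of $\theta'$ in $A$. Then $(A_1\cap A^\flat,\zeta)$ is a linear model of $\theta'$ in $A^\flat$. So $\chi^\flat$ is induced from a representation $\psi$ of $1+(A_1\cap A^\flat)$ on which $1+(A_1\cap I')$ acts through $\zeta$. The set $(1+J)\smallsetminus(1+J')$ is stable under conjugation. It therefore suffices to show that $\psi(1+b)$ has trace zero for every $b\in(A_1\cap J)\smallsetminus J'$.

For such $b$ we have $xb\in(A_1\cap I)\smallsetminus I'$. The hypothesis and Lemma \ref{step}(a) give $S(\chi)=(I/I')^*$. By Lemma \ref{model}(b), there is $a\in A_1$ with $\{a,xb\}\neq1$. Hence $\{xa,b\}\neq 1$ by Lemma \ref{balanced}(a). Since $xa\in A_1\cap A^\flat$, conjugation by $\psi(1+xa)$ multiplies $\psi(1+b)$ by a scalar different from $1$. So the trace vanishes.
\end{proof}

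\section{Some results on the number of representations}\label{sec:counting}

Put $D=d^2-1$. Throughout, $\NN$ contains $0$, and $e_1,\dots,e_n$ is the standard basis of $\NN^n$.

\subsection{The lower bound and a first reduction}\label{sec:reduction}

\begin{Lemma}\label{lower}
For all $p$ and $d$, one has $r_N(\SL_d(R))\geq N^{2^n-2-o(1)}$.
\end{Lemma}

\begin{proof}
Let $N_s=|\SL_d(R/\m^s)|$, so that $\log_qN_s\sim Ds^n/n!$. The kernel of $\SL_d(R/\m^{2s})\to\SL_d(R/\m^s)$ is abelian of index $N_s$. Hence all irreducible representations of $\SL_d(R/\m^{2s})$ have dimension at most $N_s$. Their number is at least $N_{2s}/N_s^2=N_s^{2^n-2+o(1)}$. We conclude because $\log N_{s+1}/\log N_s\to1$.
\end{proof}

Choose a regular system of parameters $x_1,\dots,x_n$ of $R$ and an integer $M\geq 2$. Put
$$
\Lambda=R/(x_1^M,\dots,x_n^M),\qquad B=\{0,\dots,M-1\}^n .
$$
Order $\NN^n$ lexicographically, the first coordinate being the most significant. For $\gamma\in B$, let $J_\gamma$ (resp.\ $J_\gamma^+$) be the ideal of $\Lambda$ generated by the $x^\delta$ with $\delta\geq\gamma$ (resp.\ $\delta>\gamma$). Then $\m J_\gamma\subset J_\gamma^+$. Since $\Lambda$ has length $M^n$, each $J_\gamma/J_\gamma^+$ is one-dimensional over $k$, with basis $x^\gamma$.

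Consider the finite groups
$$
\Gamma=\Gamma^{(0)}=1+\Mat_d(\m\Lambda),\qquad \Gamma^{(j)}=1+\Mat_d(x_1^j\Lambda)\quad(j\geq1).
$$
For $\gamma\in B\smallsetminus\{0\}$, put $\Gamma_\gamma=1+\Mat_d(J_\gamma)$ and $\Gamma_\gamma^+=1+\Mat_d(J_\gamma^+)$. These subgroups form a central series of $\Gamma$. The basis $x^\gamma$ identifies $\Gamma_\gamma/\Gamma_\gamma^+$ with $V=\Mat_d(k)$, and we call the image $\bar u\in V$ of $u\in\Gamma_\gamma$ its \emph{leading term} at $\gamma$. Conjugation by $\Gamma$ does not change leading terms. If $u\in\Gamma_\gamma$, $v\in\Gamma_{\gamma'}$ and $\gamma+\gamma'\in B$, then $[u,v]\in\Gamma_{\gamma+\gamma'}$, and its leading term is the Lie bracket $[\bar u,\bar v]$.

Until the end of subsection \ref{sec:proof}, we assume $p\nmid d$ and $n\geq 2$. Then $V=k\oplus\g$, where $k$ denotes the scalar matrices and $\g=\mathfrak{sl}_d(k)$.

\begin{Proposition}\label{upper}
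For every $\varepsilon>0$ there is a constant $C$, independent of $M$, with the following property. For all $N\geq 1$, at most $CN^{2^n-2+\varepsilon}$ irreducible representations of $\Gamma$ are trivial on scalar matrices and have dimension at most $N$.
\end{Proposition}

This implies Theorem \ref{main}(a). Indeed, let $G_1$ be the kernel of $\SL_d(R)\to\SL_d(k)$. Since $p\nmid d$, the group $\Gamma$ is the direct product of its scalar matrices and the image of $G_1$. Any finite set of continuous irreducible representations of $G_1$ factors through this image when $M$ is large. So the proposition bounds $r_N(G_1)$. Finally $r_N(\SL_d(R))\leq|\SL_d(k)|\,r_N(G_1)$ by Frobenius reciprocity, and Lemma \ref{lower} gives the opposite estimate.

The proof of the proposition needs two kinds of preparation.

\subsection{Combinatorial preparations}

\begin{Definition}
A \emph{system} on $\NN^e$ is a family of $k$-subspaces $k\subset T_\delta\subset V$, $\delta\in\NN^e$, which increases in each coordinate of $\delta$ and has finite \emph{size}
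$$
|T|=\sum_\delta\codim T_\delta .
$$
For two systems we put $[T,U]_\gamma=k+\sum_{\delta+\delta'=\gamma}[T_\delta,U_{\delta'}]$.
\end{Definition}

Fixing the first coordinate cuts a system $T$ on $\NN^e$ into \emph{layers} $T^0\subset T^1\subset\cdots$, which are systems on $\NN^{e-1}$.

\begin{Lemma}\label{few}
For fixed $e,d,q$, the number of systems on $\NN^e$ of size at most $\rho$ is $q^{o(\rho)}$.
\end{Lemma}

\begin{proof}
We use induction on $e$; the case $e=0$ is clear. Given $\varepsilon>0$, choose $c_*$ such that for every $c>c_*$ there are at most $q^{\varepsilon c}$ systems of size $c$ on $\NN^{e-1}$. The sizes of the layers form a partition of an integer at most $\rho$, so there are $q^{o(\rho)}$ possibilities for them. Once the sizes are fixed, there are at most $q^{\varepsilon\rho}$ choices for the layers of size greater than $c_*$. Layers of equal size coincide, so the number of choices for the other layers is bounded in terms of $c_*$.
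\end{proof}

\begin{Lemma}\label{bracket}
If $T,U$ are systems on $\NN^e$ and $e\geq1$, then
$$
|[T,U]|\leq2^{e-1}(|T|+|U|).
$$
\end{Lemma}

\begin{proof}
The $j$-th layer of $[T,U]$ contains $[T^{\lfloor j/2\rfloor},U^{\lceil j/2\rceil}]$. As $j$ varies, each layer of $T$ or $U$ occurs here at most twice. By induction it is therefore enough to treat $e=1$. We may pass to $V/k=\g$ and extend scalars to $\bar k$.

We use the following theorem of Kempf \cite[Thm.~3.4, Cor.~3.5]{Ke}. Let a connected semisimple group over an algebraically closed field act linearly, and let $\mu\neq0$ be a vector with $0$ in its orbit closure. Then the stabilizer of $\mu$ lies in a proper parabolic subgroup.

Take for $\mu\in\g^*\otimes\g^*\otimes\g$ the bracket, acted on by $\SL(\g)^3$. Its stabilizer contains the diagonal image of $\SL_d(\bar k)$, which acts irreducibly on $\g$ because $p\nmid d$. A proper parabolic subgroup of $\SL(\g)^3$ preserves a non-zero proper subspace in one of the factors. So $0$ is not in the orbit closure of $\mu$.

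Choose three gradings of $\g$ by $\NN$ that split the filtrations $T$, $U$ and $[T,U]$. The last filtration is exhaustive because $\g$ is perfect. The average degrees are
$$
\bar a=|T|/D,\qquad\bar b=|U|/D,\qquad\bar c=|[T,U]|/D .
$$
The component of $\mu$ from degrees $(a,b)$ to degree $c$ vanishes unless $c\leq a+b$. If $\bar c>\bar a+\bar b$, every non-zero component satisfies
$$
(a-\bar a)+(b-\bar b)-(c-\bar c)>0.
$$
The centred degrees, multiplied by $D$, then define a one-parameter subgroup of $\SL(\g)^3$ that drives $\mu$ to $0$. This is impossible, so $\bar c\leq\bar a+\bar b$.
\end{proof}

\subsection{Preparations on leading terms}

\subsubsection{Supports}

Let $\chi\in\Irr(\Gamma^{(a)})$, and let $\gamma\in B\smallsetminus\{0\}$ have $\gamma_1\geq a$. We write $U_\gamma(\chi)\subset V$ for the subgroup attached in Lemma \ref{step} to $\Gamma_\gamma^+\subset\Gamma_\gamma$. It consists of the leading terms of the elements of $\Gamma_\gamma$ at which $\chi$ is non-zero. We put $U_\gamma(\chi)=V$ for $\gamma\notin B$, and $U_0(\chi)=k$ when $a=0$.

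\begin{Lemma}\label{supports}
\begin{enumerate}
\item[(a):] $U_\gamma(\chi)$ is a $k$-subspace containing $k$, and $U_\gamma(\chi)\subset U_{\gamma+e_i}(\chi)$ for all $i$.
\item[(b):] If $\chi^\flat$ is an irreducible constituent of $\chi|_{\Gamma^{(a+1)}}$ and $\gamma_1\geq a+1$, then
$$
U_\gamma(\chi)\subset U_\gamma(\chi^\flat)\subset U_{\gamma+e_1}(\chi).
$$
\item[(c):] If $j\geq a$ and $\tau$ is an irreducible constituent of $\chi|_{\Gamma^{(j)}}$, then
$$
|\Gamma^{(a)}\cdot\tau|\;\tau(1)^2=\prod_{\gamma\neq0,\ \gamma_1\geq j}[V:U_\gamma(\chi)].
$$
\end{enumerate}
\end{Lemma}

\begin{proof}
Write $\Gamma^{(a)}=1+A$. For (a) and (b) we may assume $\gamma\in B\smallsetminus\{0\}$. Scalar matrices are central, so $\chi$ does not vanish at them, and $k\subset U_\gamma(\chi)$. A line $l\subset V$ defines a simple pair $J'\subset J$ in $A$, where $J'=\Mat_d(J_\gamma^+)$ and $J/J'=l$. By Lemma \ref{step}(a), the subgroup attached to this pair is $U_\gamma(\chi)\cap l$. It equals $0$ or $l$ by Lemma \ref{model}(b). Hence $U_\gamma(\chi)$ is a $k$-subspace.

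If $\gamma+e_i\notin B$, the inclusions into $U_{\gamma+e_i}(\chi)$ are trivial. Otherwise the same line defines a simple pair $I'\subset I$ at $\gamma+e_i$, and multiplication by $x_i$ identifies the two quotients. Proposition \ref{shift} with $A^\flat=A$ shows that $U_{\gamma+e_i}(\chi)\cap l=0$ implies $U_\gamma(\chi)\cap l=0$. This proves (a). Taking $i=1$ and $1+A^\flat=\Gamma^{(a+1)}$ gives the second inclusion in (b). The first inclusion holds because $\chi|_{\Gamma^{(a+1)}}$ is a sum of conjugates of $\chi^\flat$.

For (c), iterating Lemma \ref{step}(b) shows that the product equals $\chi(1)^2/\langle\chi,\chi\rangle_{\Gamma^{(j)}}$. This is the left-hand side, since $\chi|_{\Gamma^{(j)}}$ is a multiple of the orbit sum of $\tau$.
\end{proof}

From now on let $\chi\in\Irr(\Gamma)$. The $U_\gamma(\chi)$ form a system $U$ on $\NN^n$. Let $c_j=|U^j|$ be the sizes of its layers. Part (c) with $a=j=0$ gives
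\begin{equation}\label{size}
\sum_{j\geq0}c_j=|U|=\rho+D,\qquad\text{where }q^\rho=\chi(1)^2.
\end{equation}

\subsubsection{Stabilizers}

Let $a\in\{0,1\}$ and $j>a$. Choose an irreducible constituent $\tau_j$ of $\chi|_{\Gamma^{(j)}}$. For $\delta\in\NN^{n-1}$ with $(a,\delta)\in B\smallsetminus\{0\}$, let $T^{a,j}_\delta\subset V$ be the set of leading terms of the elements of $\Gamma_{(a,\delta)}$ that fix $\tau_j$. This set does not depend on the choice of $\tau_j$. As before, we put $T^{a,j}_\delta=V$ if $(a,\delta)\notin B$, and $T_0^{0,j}=k$.

\begin{Lemma}\label{stabilizers}
Each $T^{a,j}$ is a system on $\NN^{n-1}$, and $T^{a,j}\subset T^{a,j+1}$. Moreover,
$$
|T^{0,j}|\leq c_j+D,\qquad|T^{1,j}|\leq c_j .
$$
\end{Lemma}

\begin{proof}
Put $H=\Gamma^{(a)}$ and $H^\flat=\Gamma^{(a+1)}$. By Lemma \ref{model}(a), $\Stab_H(\tau_j)=1+A''$ for an $R$-module $A''$. This group contains the scalar matrices of $H$. Hence $T^{a,j}$ is a system.

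Take $\tau_{j+1}$ under $\tau_j$. An element fixing $\tau_j$ can be multiplied by an element of $\Gamma^{(j)}\subset H^\flat$ so that it fixes $\tau_{j+1}$. This does not change its leading term at $(a,\delta)$, which proves the inclusion.

For the sizes, choose constituents $\psi\in\Irr(H)$ and $\psi^\flat\in\Irr(H^\flat)$ of $\chi$, with $\psi$ over $\psi^\flat$ and $\psi^\flat$ over $\tau_j$. By Lemma \ref{supports}(c) and (b),
$$
[H:\Stab_H(\tau_j)H^\flat]=\frac{|H\cdot\tau_j|}{|H^\flat\cdot\tau_j|}
=\prod_{\gamma_1\geq j}\frac{[V:U_\gamma(\psi)]}{[V:U_\gamma(\psi^\flat)]}
\leq\prod_{\gamma_1\geq j}\frac{[V:U_\gamma(\psi)]}{[V:U_{\gamma+e_1}(\psi)]}.
$$
The last product telescopes to $\prod_{\gamma_1=j}[V:U_\gamma(\psi)]$. This is at most $q^{c_j}$, since $U_\gamma(\chi)\subset U_\gamma(\psi)$. The index on the left equals $q^{|T^{0,j}|-D}$ for $a=0$ and $q^{|T^{1,j}|}$ for $a=1$.
\end{proof}

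\subsubsection{Forced values}

\begin{Lemma}\label{forced}
Let $\chi_1,\chi_2\in\Irr(\Gamma)$ be trivial on scalar matrices. Let $\gamma=(i,\delta)\in B\smallsetminus\{0\}$ and $\beta\in V^*$ satisfy $O_{\Gamma_\gamma}(\chi_2)=\beta\,O_{\Gamma_\gamma}(\chi_1)$. Then $\beta$ is trivial on
\begin{enumerate}
\item[(a):] $[U^0(\chi_1),U^0(\chi_2)]_\delta$, if $i=0$;
\item[(b):] $[T^{a,j}(\chi_1),U^j(\chi_2)]_\delta$, if $i=a+j$ with $a\in\{0,1\}$ and $j>a$.
\end{enumerate}
\end{Lemma}

\begin{proof}
Choose $\theta_1\in O_{\Gamma_\gamma}(\chi_1)$ and put $\theta_2=\beta\theta_1$. Both are trivial on scalar matrices, so $\beta$ is trivial on $k$. Let $E\subset\Gamma$ be their common stabilizer, and let $\psi_1,\psi_2\in\Irr(E)$ be the Clifford correspondents of $\chi_1,\chi_2$.

Fix a decomposition $\gamma=\gamma'+\gamma''$ and leading terms $\bar u,\bar v$ at $\gamma',\gamma''$ that contribute to the bracket in (a) or (b). We may assume $\gamma',\gamma''\neq0$, since otherwise $[\bar u,\bar v]=0$. We must show that $\beta([\bar u,\bar v])=1$.

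The character $\chi_2$ is induced from $\psi_2$, and conjugation preserves leading terms. So there is $v\in E\cap\Gamma_{\gamma''}$ with leading term $\bar v$ at which the character $\psi_2$ is non-zero. By Lemma \ref{good}(b), $c_{\theta_2}(u,v)=1$ for all $u\in E\cap\Gamma_{\gamma'}$. By Lemma \ref{good}(a), it remains to find $u\in E\cap\Gamma_{\gamma'}$ with leading term $\bar u$ and $c_{\theta_1}(u,v)=1$.

In case (a), choose $u$ in the support of $\psi_1$, in the same way as $v$.

In case (b), put $K=\Gamma^{(j)}$. This group contains $\Gamma_\gamma$ and $v$, and it lies in $\Gamma_{\gamma'}^+$. Let $\tau\in\Irr(K)$ lie under $\chi_1$ and over $\theta_1$, with Clifford correspondent $\tau_0\in\Irr(E\cap K)$. Choose $u\in\Gamma_{\gamma'}$ fixing $\tau$ and having leading term $\bar u$. After multiplying by an element of $K$, we may assume $u\in E$. Then $u$ fixes $\tau_0$.

The quotient of $\langle u\rangle(E\cap K)$ by $E\cap K$ is cyclic, so $\tau_0$ extends to a representation $\psi$ of the former group. By Burnside's theorem, the operators $\psi(uz)$, $z\in E\cap K$, span all endomorphisms. One of them therefore has non-zero trace. Replace $u$ by that element $uz$. The leading term is unchanged, and Lemma \ref{good}(b) gives $c_{\theta_1}(u,v)=1$.
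\end{proof}

\subsection{Proof of Proposition \ref{upper}}\label{sec:proof}

\begin{proof}
Fix an integer $c_*\geq1$, to be taken large at the end. Let $\chi\in\Irr(\Gamma)$ be trivial on scalar matrices. Let $j_0$ be the least $j\geq2$ with $c_j\leq c_*$. Then
\begin{equation}\label{jzero}
j_0\leq2+|U|/c_*.
\end{equation}
Define the \emph{type} of $\chi$ to be the triple
$$
U,\qquad(T^{0,j})_{1\leq j\leq j_0},\qquad(T^{1,j})_{j\geq j_0}.
$$
We switch from $a=0$ to $a=1$ at $j_0$ because the error $D$ in Lemma \ref{stabilizers} is negligible only for large layers.

After shifting the index $j$, and completing the second family by layers of size zero, each entry of the triple is a system on $\NN^n$. Its size is $O(\rho+1)$ by Lemma \ref{stabilizers}, \eqref{size} and \eqref{jzero}. By Lemma \ref{few}, the characters of degree at most $N$ have $N^{o(1)}$ possible types, uniformly in $M$.

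Fix a type. It determines $\rho$. For $\gamma=(i,\delta)$, put
$$
Y_\gamma=\begin{cases}
[U^0,U^0]_\delta&\text{if }i=0,\\
[T^{0,i},U^i]_\delta&\text{if }1\leq i\leq j_0,\\
[T^{1,i-1},U^{i-1}]_\delta&\text{if }i>j_0.
\end{cases}
$$
Apply Lemma \ref{bracket} with $e=n-1$ to each layer, and use Lemma \ref{stabilizers}. This gives
\begin{align*}
\sum_\gamma\codim Y_\gamma
&\leq2^{n-1}\sum_{i\leq j_0}c_i+2^{n-2}Dj_0+2^{n-1}\sum_{i\geq j_0}c_i\\
&\leq2^{n-1}(|U|+c_*)+2^{n-2}D\,(2+|U|/c_*)\\
&\leq\big(2^{n-1}+2^{n-2}D/c_*\big)\rho+C',
\end{align*}
where $C'$ depends only on $n,d,c_*$.

We now count the characters of this type by running through $B\smallsetminus\{0\}$ in decreasing order. Suppose that $O_{\Gamma_\gamma^+}(\chi)$ has been specified, and let $\chi_1$ be one character of the given type with this orbit. By Lemma \ref{step}(c), every possible orbit on $\Gamma_\gamma$ has the form $\beta\,O_{\Gamma_\gamma}(\chi_1)$. Each such orbit arises from exactly $[V:U_\gamma]$ characters $\beta$. By Lemma \ref{forced}, all of these $\beta$ are trivial on $Y_\gamma$. So there are at most $[V:Y_\gamma]/[V:U_\gamma]$ possibilities for $O_{\Gamma_\gamma}(\chi)$.

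At the first step $\Gamma_\gamma^+$ is trivial. At the last step $\Gamma_\gamma=\Gamma$, and the orbit is $\chi$ itself. Hence the number of characters of the given type is at most
$$
\prod_{\gamma\in B\smallsetminus\{0\}}\frac{[V:Y_\gamma]}{[V:U_\gamma]}
\leq q^{(2^{n-1}-1+2^{n-2}D/c_*)\rho+C'}
=q^{C'}\chi(1)^{2^n-2+2^{n-1}D/c_*}.
$$
Choose $c_*$ with $2^{n-1}D/c_*<\varepsilon$ and sum over the types. This proves the proposition, and with it Theorem \ref{main}(a).
\end{proof}

\subsection{The universal lattices}\label{sec:universal}

Let $d\geq3$ and $P=\ZZ[y_1,\dots,y_{n-1}]$. All residue characteristics are now allowed. The letter $C$ denotes constants that depend only on $d$ and $n$.

The Steinberg group $\St_d(P)$ has generators $e_{ij}(a)$, for $i\neq j$ and $a\in P$, subject to the usual relations between elementary matrices. It is perfect, and it is generated by the $h=nd(d-1)$ elements $e_{ij}(1)$ and $e_{ij}(y_l)$. We use three classical results.
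\begin{enumerate}
\item[(i):] The map $\St_d(P)\to\SL_d(P)$ is surjective (Suslin \cite{Su}).
\item[(ii):] For a commutative local ring $F$, the map $\St_d(F)\to\SL_d(F)$ is surjective with central kernel (Stein \cite[Thm.~2.13]{St}).
\item[(iii):] The Schur multipliers $H_2(\SL_d(\mathbb{F}_q),\ZZ)$ have order bounded by an absolute constant (Steinberg \cite{Sb}).
\end{enumerate}

\subsubsection{Additive characters}

For a character $\psi$ of the additive group of a commutative ring, let $\Ann\psi$ be the largest ideal contained in its kernel.

\begin{Lemma}\label{additive}
For $N\geq2$, at most $N^C$ characters $\psi$ of $P$ satisfy $|P/\Ann\psi|\leq N$.
\end{Lemma}

\begin{proof}
First let $R$ be the completion of $P$ at a maximal ideal of norm $q$. We count the characters of $R$ whose annihilator has colength $\ell\geq 1$. They factor through the ring $\Lambda$ of subsection \ref{sec:reduction}, with $M=\ell+1$. The set
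$$
\Sigma=\{\gamma\in B:\Ann\psi\cap J_\gamma\subset J_\gamma^+\}
$$
has $\ell$ elements and is closed under decreasing a coordinate. There are at most $2^{n\ell}$ such sets: one recovers $\Sigma$ by exploring it from $0$ and recording, for each element, which of its $n$ successors lie in $\Sigma$.

Let $\psi,\psi'$ have the same set $\Sigma$, and suppose that they agree on $J_\gamma^+$. Put $\delta=\lfloor\gamma/2\rfloor$ and $\delta'=\lceil\gamma/2\rceil$, coordinatewise. If $\delta,\delta'\notin\Sigma$, choose
$$
f\in(\Ann\psi\cap J_\delta)\smallsetminus J_\delta^+,\qquad f'\in(\Ann\psi'\cap J_{\delta'})\smallsetminus J_{\delta'}^+ .
$$
Then $J_\gamma=\Lambda ff'+J_\gamma^+$, and both characters are trivial on $\Lambda ff'$. So they agree on $J_\gamma$. At most $2^{n+1}\ell$ values of $\gamma$ have $\delta\in\Sigma$ or $\delta'\in\Sigma$. The local count is therefore at most $2^{n\ell}q^{2^{n+1}\ell}\leq q^{C\ell}$.

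A character as in the statement is a product of local ones, and their colengths define an effective zero-cycle on $\operatorname{Spec}P$ of norm at most $N$. The Dirichlet series counting these cycles by norm is the Riemann zeta function evaluated at $s-n+1$. It converges at $s=n+1$, so there are $O(N^{n+1})$ such cycles. Each of them carries at most $N^C$ characters.
\end{proof}

\subsubsection{The level of a representation}

\begin{Lemma}\label{level}
Let $F$ be a finite local quotient of $P$, and put $r=nD+hD^2$.
\begin{enumerate}
\item[(a):] $|\St_d(F)|\leq|F|^C$.
\item[(b):] Let $\pi$ be an irreducible representation of $\St_d(F)$ such that $\pi(e_{12}(a))$ is non-scalar for all $a\neq0$. Then there are characters $\psi_1,\dots,\psi_r$ of $F$ with
$$
\bigcap_i\Ann\psi_i=0\qquad\text{and}\qquad|F/\Ann\psi_i|\leq\dim\pi .
$$
\end{enumerate}
\end{Lemma}

\begin{proof}
Write $\m$ for the maximal ideal of $F$ and $k=\mathbb{F}_q$ for its residue field. Put $G=\SL_d(F)$.

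(a) By (ii), $\St_d(F)$ is a perfect central extension of $G$. Its order is thus at most $|G|\,|H_2(G,\ZZ)|$. If $F$ is a field, use (iii). Otherwise choose an ideal $J\subset\m$ of length one. Let $W\simeq\mathfrak{sl}_d(k)$ be the kernel of $G\to\bar G=\SL_d(F/J)$. The Hochschild--Serre spectral sequence gives
$$
|H_2(G,\ZZ)|\leq|H_2(\bar G,\ZZ)|\cdot|H_1(\bar G,W)|\cdot|(W\otimes_\ZZ W)_{\bar G}|.
$$
Since $\bar G$ has $h$ generators, $H_1(\bar G,W)$ is a subquotient of $W^h$. The $\ZZ[\bar G]$-module $W$ is generated by one off-diagonal matrix unit, so the last factor is at most $|W|$. Induction on the length of $F$ proves (a).

(b) We first show that the socle $J$ of $F$ has dimension at most $r$ over $k$. We may assume that $F$ is not a field, so that $J\subset\m$. The congruence subgroup $W=G(J)\simeq\mathfrak{sl}_d(k)\otimes_kJ$ is central in $G(\m)$.

By (ii), $\pi$ is a projective representation of $G$. Commutators of lifts define a $G$-invariant bimultiplicative pairing $W\times G(\m)\to\mathbb{C}^\times$. Let $W_0\subset W$ be its left kernel. Since $\mathfrak{sl}_d(k)$ is perfect, the commutator subgroup of $G(\m)$ is $G(\m^2)$. As $\dim_k\m/\m^2\leq n$, it follows that $[W:W_0]\leq q^{nD}$.

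The preimage of $W_0$ in $\St_d(F)$ is normal and acts by commuting operators. Its weights in $\pi$ form one orbit $\{\lambda^g\}$, and the ratios $\lambda^g/\lambda$ are characters of $W_0$. By the cocycle relation, they all lie in the $G$-submodule of $W_0^*$ generated by the $h$ ratios belonging to the generators of $\St_d(F)$. The ring $\ZZ[G]$ acts on $W_0$ through its image in $\End_k(\mathfrak{sl}_d(k))$. So this submodule has at most $q^{hD^2}$ elements.

Consequently the elements of $W$ that act by scalars form a subgroup of index at most $q^r$. By hypothesis this subgroup meets $e_{12}(J)$ trivially. Hence $\dim_kJ\leq r$.

The group $e_{12}(F)$ acts faithfully, so the annihilators of the characters of $F$ occurring in $\pi$ have zero intersection. We can choose $r$ of these characters, with repetitions if needed, such that the intersection of their annihilators meets $J$ trivially. That intersection is then zero, since every non-zero ideal meets the socle.

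Finally, let $\psi$ occur in $\pi$. Some pair $(\psi,\psi')$ occurs in the restriction of $\pi$ to the abelian group $e_{12}(F)e_{13}(F)$. Conjugating by $e_{32}(F)$ shows that $(\psi,\psi'\cdot\psi(a\,\cdot))$ occurs for every $a\in F$. These are $|F/\Ann\psi|$ distinct characters, so $|F/\Ann\psi|\leq\dim\pi$.
\end{proof}

\subsubsection{Proof of Theorem \ref{main}(b)}

\begin{proof}
The group $\SL_d(P)$ is dense in $\SL_d(\ZZ_p[\![y_1,\dots,y_{n-1}]\!])$, so Lemma \ref{lower} gives the lower bound.

For the upper bound, (i) allows us to count irreducible representations $\pi$ of $\St_d(P)$ with finite image and dimension at most $N$, where $N\geq2$. Let
$$
I=\{a\in P:\pi(e_{12}(a))\text{ is scalar}\}.
$$
For $a\in I$ and $b\in P$, the element $e_{13}(ab)=[e_{12}(a),e_{23}(b)]$ acts trivially, and so do its conjugates $e_{ij}(\pm ab)$. Thus $I$ is an ideal of finite index, and $\pi$ factors through $\St_d(P/I)$.

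Write $P/I=\prod_\nu F_\nu$ with $F_\nu$ local. Then $\St_d(P/I)=\prod_\nu\St_d(F_\nu)$. Indeed, generators belonging to different factors commute. For opposite roots one sees this by writing $e_{ji}(b)=[e_{jl}(b),e_{li}(1_\nu)]$, where $1_\nu$ is the identity of the factor containing $b$.

So $\pi$ is an external tensor product of representations $\pi_\nu$, each of which satisfies the hypothesis of Lemma \ref{level}(b). Multiplying the local characters over $\nu$, we obtain characters $\psi_1,\dots,\psi_r$ of $P$ with
$$
I=\bigcap_i\Ann\psi_i,\qquad|P/\Ann\psi_i|\leq\prod_\nu\dim\pi_\nu\leq N.
$$
By Lemma \ref{additive}, there are at most $N^C$ possible ideals $I$. Each has index at most $N^r$. By Lemma \ref{level}(a), $\St_d(P/I)$ has at most $N^C$ elements, and hence at most $N^C$ irreducible representations.
\end{proof}

\subsection{What about bad primes and other groups?}\label{sec:questions}

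The hypothesis $p\nmid d$ was used to split off the scalar matrices and, in Lemma \ref{bracket}, to know that the adjoint representation is irreducible. When $p\mid d$, the Lie algebra $\mathfrak{sl}_d(k)$ has a centre, and the proof of that lemma breaks down. A universal lattice involves these primes, as well as the central extensions coming from $K_2$.

\begin{Question}
What is $\alpha(\SL_d(R))$ when $p\mid d$? What is the exponent of the universal lattice?
\end{Question}

In the other direction, the lower bound and Lemma \ref{bracket} carry over to Chevalley groups with irreducible adjoint representation. Type $A$ is used in an essential way only through the associative algebra in Lemma \ref{balanced}.

\begin{Question}
Let $\mathbf{G}$ be a simple, simply connected Chevalley group for which $p$ is very good, and let $n\geq2$. Is $\alpha(\mathbf{G}(R))=2^n-2$?
\end{Question}

\end{document}
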